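\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage,amssymb,amsmath,enumerate}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\theoremstyle{remark}
\newtheorem{claim}{Claim}

\def\Lip{\operatorname{Lip}}
\def\lip{\operatorname{lip}}
\def\diam{\operatorname{diam}}
\def\dist{\operatorname{dist}}
\def\F{\mathcal{F}}
\def\cP{\mathcal{P}}
\def\E{\mathbb E}
\def\PP{\mathbb P}
\def\zet{\mathbb Z}
\def\setsep{:\;}

\begin{document}
\title{Lipschitz-free spaces isomorphic to $\ell_1$ and random partitions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the separable metric spaces $M$ for which the space of $\alpha$-H\"older functions on $M$, $0<\alpha<1$, is isomorphic to $\ell_\infty$, or equivalently, for which the Lipschitz-free space over the snowflake $M^\alpha$ is isomorphic to $\ell_1$. This happens if and only if $M^\alpha$ embeds stochastically into ultrametric spaces. The proof converts a linear projection into random partitions and applies to every separable metric space. It shows that the property $\F(M)\simeq\ell_1$ passes to all infinite subsets and all snowflakes of $M$, and that an infinite countable Gromov hyperbolic graph has this property if and only if it has property A.
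\end{abstract}
\maketitle

\section*{Introduction}

The Lipschitz-free space $\F(M)$ over a metric space $M$ is the natural predual of the space $\Lip_0(M)$ of Lipschitz functions vanishing at a base point. C\'uth, Doucha and Wojtaszczyk \cite{CDW} proved that $\F(M)$ contains a complemented copy of $\ell_1$ whenever $M$ is infinite. They also found a convergent sequence whose free space does not even embed into $L_1$. So $\ell_1$ is the smallest infinite-dimensional free space, and the size of $M$ does not decide whether $\F(M)\simeq \ell_1$. This paper is about the geometry that does decide it.

The question is oldest for H\"older functions. For $0<\alpha<1$, denote by $M^\alpha$ the snowflake $(M,d^\alpha)$, so that $\Lip_0(M^\alpha)$ is the space of $\alpha$-H\"older functions on $M$. This space is isomorphic to $\ell_\infty$ if $M$ is an interval (Ciesielski \cite{Ci}), an infinite compact subset of $\mathbb R^n$ (Bonic, Frampton and Tromba \cite{BFT}), an infinite compact doubling space (see \cite{We}), or an infinite compact space of finite Nagata dimension (Gartland \cite{Ga}). Weaver asked whether the same holds for every infinite compact $M$. Kalton \cite{Ka} showed that it fails for infinite-dimensional compact convex subsets of Hilbert space. Our first result gives a necessary and sufficient condition.

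Let $u(M)$ be the infimum of the constants $C$ such that every finite set $N\subset M$ carries a random ultrametric $\rho$ with
$$d(x,y)\le\rho(x,y)\quad\text{and}\quad \E\rho(x,y)\le C\,d(x,y),\qquad x,y\in N.$$
If $u(M)<\infty$, we say that $M$ \emph{embeds stochastically into ultrametric spaces}. Let $\lambda(M)$ be the projection constant of $\Lip_0(M)$, i.e., the infimum of all $\lambda$ such that $\Lip_0(M)$ is $\lambda$-complemented in every Banach space containing it. Thus $\lambda(M)<\infty$ means that $\Lip_0(M)$ is injective.

\begin{thm}\label{t:holder}
Let $M$ be an infinite separable metric space and $0<\alpha<1$. The following conditions are equivalent.
\begin{enumerate}[\upshape (i)]
\item $\F(M^\alpha)$ is isomorphic to $\ell_1$.
\item $\Lip_0(M^\alpha)$ is isomorphic to $\ell_\infty$.
\item $\Lip_0(M^\alpha)$ is injective.
\item $M^\alpha$ embeds stochastically into ultrametric spaces.
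\end{enumerate}
If $M$ is compact, they are also equivalent to
\begin{enumerate}[\upshape (i)]\setcounter{enumi}{4}
\item The little H\"older space $\lip_0(M^\alpha)$ is isomorphic to $c_0$.
\end{enumerate}
Moreover,
$$\frac{\alpha(1-\alpha)}{304}\,u(M^\alpha)\le\lambda(M^\alpha)\le 8\,u(M^\alpha).$$
\end{thm}

The passage from random trees to $\ell_1$ is known. For finite spaces it underlies the embeddings of the earth mover distance in \cite{Ch,IT}, and for infinite spaces it was developed by Gartland \cite{Ga}. The new implication is (iii)$\Rightarrow$(iv). It says that whenever a H\"older space is isomorphic to $\ell_\infty$, by whatever operator, random ultrametrics account for it. We know of no earlier converse of this kind.

The same argument gives information without snowflaking. Call a partition \emph{$\Delta$-bounded} if all its classes have diameter at most $\Delta$. The \emph{separation modulus} $\sigma(M)$ is the infimum of all $\sigma$ such that, for every finite $N\subset M$ and every $\Delta>0$, some random $\Delta$-bounded partition of $N$ separates each pair $x,y\in N$ with probability at most $\sigma d(x,y)/\Delta$. Such partitions come from computer science \cite{Ba,CCGGP}, and Lee and Naor \cite{LN} used them to extend Lipschitz maps.

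\begin{thm}\label{t:general}
Let $M$ be an infinite separable metric space such that $\Lip_0(M)$ is injective; for example, let $\F(M)$ be isomorphic to $\ell_1$ or to $L_1$. Then
\begin{enumerate}[\upshape (i)]
\item $\sigma(M)\le 304\,\lambda(M)$.
\end{enumerate}
Consequently,
\begin{enumerate}[\upshape (i)]\setcounter{enumi}{1}
\item For every nonempty $N\subset M$, the space $\F(N)$ is complemented in $\F(M)$. In particular, if $\F(M)\simeq\ell_1$, then $\F(N)\simeq\ell_1$ for every infinite $N\subset M$.
\item $\F(M^\alpha)\simeq\ell_1$ for every $0<\alpha<1$.
\end{enumerate}
\end{thm}

There is a second class of spaces for which we obtain a complete answer. We regard a connected graph as the set of its vertices with the path metric, and we allow infinite degrees. We say that it has \emph{property A} if for every $\varepsilon>0$ there are $R\in\mathbb N$ and probability measures $\mu_x$ supported in the balls $B(x,R)$ such that $\|\mu_x-\mu_y\|_1\le\varepsilon$ for adjacent $x,y$. For graphs of bounded degree this is equivalent to Yu's property A, see \cite{HR}.

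\begin{thm}\label{t:hyp}
Let $G$ be a countably infinite connected graph. If $\Lip_0(G)$ is injective, then $G$ has property A. If $G$ is Gromov hyperbolic, the following conditions are equivalent.
\begin{enumerate}[\upshape (i)]
\item $\F(G)$ is isomorphic to $\ell_1$.
\item $\Lip_0(G)$ is injective.
\item $G$ has property A.
\item There are $C>0$ and a random tree $T$ on the vertex set of $G$ such that $\E\, d_T\le Cd$, where each edge $\{x,y\}$ of $T$ has length $d(x,y)$. (The edges of $T$ need not be edges of $G$.)
\end{enumerate}
\end{thm}

Gartland \cite{Ga} proved that infinite hyperbolic groups satisfy (i), using stochastic embeddings of their boundaries. Theorem \ref{t:hyp} identifies the exact condition behind this result.

We do not obtain a characterization for arbitrary metric spaces, nor for free spaces that merely embed into $L_1$. Both problems are stated in the last section.

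All Banach spaces are real, and $X\simeq Y$ means that $X$ and $Y$ are linearly isomorphic. We write $\|\cdot\|$ for the norm of any $\ell_1$ space and $B(x,r)$ for a closed ball. A partition \emph{separates} two points if they lie in different classes.

\section{Basic facts about free spaces and random partitions}

Let $(M,d)$ be a separable metric space with a base point $0$. The space $\F(M)$ is the closed span of the evaluations $\delta_x$ in $\Lip_0(M)^*$, and $\F(M)^*=\Lip_0(M)$. A Lipschitz map from $M$ to a Banach space that vanishes at $0$ extends to an operator on $\F(M)$ whose norm is the Lipschitz constant of the map. If $0\in N\subset M$, then $\F(N)$ is a subspace of $\F(M)$, and the two coincide if $N$ is dense. Changing the base point gives an isometric space. See \cite{CDW,We} for these facts.

Put $\widetilde M=\{(v,w)\in M\times M\setsep v\ne w\}$. We call its elements \emph{edges}, and denote by $\mathbf 1_{(v,w)}$ the unit vectors of $\ell_1(\widetilde M)$. Define $\partial:\ell_1(\widetilde M)\to\F(M)$ and $\nabla:\Lip_0(M)\to\ell_\infty(\widetilde M)$ by
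$$\partial\mathbf 1_{(v,w)}=\frac{\delta_v-\delta_w}{d(v,w)},\qquad \nabla f(v,w)=\frac{f(v)-f(w)}{d(v,w)}.$$
Then $\|\partial\|\le1$ and $\nabla$ is an isometric embedding. A vector $F_x$ with $\partial F_x=\delta_x$ should be thought of as a flow from $x$ to $0$. The next two lemmas are standard. They relate injectivity to a Lipschitz choice of such flows.

\begin{lemma}\label{l:flows}
Let $M$ be infinite and let $D\ni0$ be a countable dense subset of $M$. Suppose that $x\mapsto F_x$ is a $C$-Lipschitz map from $D$ to $\ell_1(\widetilde D)$ with $F_0=0$ and $\partial F_x=\delta_x$ for all $x\in D$. Then $\lambda(M)\le C$ and $\F(M)\simeq\ell_1$.
\end{lemma}
\begin{proof}
The map extends to an operator $S:\F(M)\to\ell_1(\widetilde D)$ with $\|S\|\le C$ and $\partial S=\mathrm{id}$. Taking adjoints, the identity of $\Lip_0(M)$ factors through $\ell_\infty$ with constant $C$, so $\lambda(M)\le C$. Moreover, $\F(M)$ is isomorphic to an infinite-dimensional complemented subspace of $\ell_1$. Every such subspace is isomorphic to $\ell_1$ by Pe{\l}czy\'nski's theorem \cite{Pe}.
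\end{proof}

\begin{lemma}\label{l:local}
Let $\Lambda>\lambda(M)$, let $N\subset M$ be finite and let $\Phi$ be a finite set of Lipschitz functions on $M$. Then there are $F_x\in\ell_1(\widetilde M)$, $x\in N$, such that for all $x,y\in N$ and $f\in\Phi$,
$$\|F_x-F_y\|\le\Lambda d(x,y)\qquad\text{and}\qquad\langle\nabla f,F_x-F_y\rangle=f(x)-f(y).$$
\end{lemma}
\begin{proof}
After subtracting constants, we may assume that $\Phi\subset\Lip_0(M)$. There is an operator $P:\ell_\infty(\widetilde M)\to\Lip_0(M)$ with $P\nabla=\mathrm{id}$ and $\|P\|<\Lambda$. The vectors $P^*\delta_x$, $x\in N$, span a finite-dimensional subspace $Z$ of $\ell_1(\widetilde M)^{**}$, and $(P^*\delta_x)(\nabla f)=f(x)$ for $f\in\Phi$. By the principle of local reflexivity \cite{LR}, there is an operator $J:Z\to\ell_1(\widetilde M)$ with $\|J\|\,\|P\|\le\Lambda$ and $\langle\nabla f,J\zeta\rangle=\zeta(\nabla f)$ for $\zeta\in Z$ and $f\in\Phi$. Put $F_x=JP^*\delta_x$.
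\end{proof}

Our partitions will be produced by correlated sampling, a technique due to Broder \cite{Br} and to Kleinberg and Tardos \cite{KT}. We recall its proof.

\begin{lemma}\label{l:sample}
Let $D$ be a countable set and let $m_x\in\ell_1(L)$, $x\in D$, be nonzero vectors with nonnegative coordinates. Then there is a random map $g:D\to L$ such that $m_x(g(x))>0$ for all $x$ and
$$\PP[g(x)\ne g(y)]\le\frac{\|m_x-m_y\|}{\|\max(m_x,m_y)\|},\qquad x,y\in D.$$
\end{lemma}
\begin{proof}
We may assume that $L$ is countable. Equip $\Omega=L\times(0,\infty)$ with the product of the counting and Lebesgue measures, and let $B_x=\{(l,s)\in\Omega\setsep s<m_x(l)\}$. Take a Poisson process of unit intensity on $\Omega\times(0,\infty)$, and regard the last coordinate as time. Let $g(x)$ be the $L$-coordinate of the earliest point that falls in $B_x$.

The earliest point that falls in $B_x\cup B_y$ is uniformly distributed on this set. If it lies in $B_x\cap B_y$, then $g(x)=g(y)$. It remains to note that the symmetric difference of $B_x$ and $B_y$ has measure $\|m_x-m_y\|$, and that their union has measure $\|\max(m_x,m_y)\|$.
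\end{proof}

The constants $u(M)$ and $\sigma(M)$ were defined through finite subsets. We shall need the corresponding objects on countable subsets.

\begin{lemma}\label{l:compact}
Let $D\subset M$ be countable and fix an enumeration of $D$.
\begin{enumerate}[\upshape (i)]
\item If $C>u(M)$, there is a random ultrametric $\rho\ge d$ on $D$ with $\E\rho\le Cd$.
\item If $\sigma>\sigma(M)$ and $\Delta>0$, there is a random map $g:D\to D$ with $d(x,g(x))\le\Delta$ and $\PP[g(x)\ne g(y)]\le\sigma d(x,y)/\Delta$ for all $x,y\in D$.
\end{enumerate}
\end{lemma}
\begin{proof}
Exhaust $D$ by an increasing sequence of finite sets. For (i), extend the random ultrametrics on these sets by $d$ to random elements of the compact metrizable space $[0,\infty]^{D\times D}$, and take a weak limit point of their laws. The ultrametric inequality and the inequality $\rho\ge d$ are countable families of closed conditions, each involving at most three points, so they hold almost surely in the limit. The bound on the expectations passes to the limit by lower semicontinuity.

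For (ii), complete the random partitions by singletons and take a weak limit point of their laws on the compact space of $\Delta$-bounded partitions of $D$. The event that $x$ and $y$ are separated is clopen, so the estimates are preserved. Let $g(x)$ be the first element of the class of $x$.
\end{proof}

Finally, for $0<\alpha\le1$ and $t>0$, put $\theta(t)=\min(t^{1-\alpha},t^{-\alpha})$. Always $\theta\le1$. Since $1-2^{-s}\ge s/2$ for $0<s\le1$, summing two geometric series gives
\begin{equation}\label{e:theta}
\sum_{k\in\zet}\theta(2^{-k}t)\le\frac2{1-\alpha}+\frac2\alpha=\frac{2}{\alpha(1-\alpha)},\qquad t>0,\quad 0<\alpha<1.
\end{equation}

\section{From projections to partitions}

This section contains the main step in the proofs of all three theorems. Throughout it, $0<\alpha\le1$ and $M^1=M$. The operator $\nabla$ refers to the metric $d^\alpha$. Diameters, balls and the length $|e|=d(v,w)$ of an edge $e=(v,w)$ refer to the original metric $d$.

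The idea is to let every point $x$ choose at random a nearby edge used by its flow. Nearby points have similar flows, so they usually choose the same edge, and points choosing the same edge are close. One difficulty is that all the flows may share a large common part, whose mass is not controlled at the scale under consideration. We remove it by working from large scales to small ones. Inside each class already constructed, we subtract the flow of one of its points.

\begin{prop}\label{p:main}
Let $\Lambda>\lambda(M^\alpha)$, let $N\subset M$ be finite, and let $k_0<k_1$ be integers with $2^{k_1}\ge\diam N$. Then there are vectors $F_x\in\ell_1(\widetilde M)$, $x\in N$, with $\|F_x-F_y\|\le\Lambda d(x,y)^\alpha$, and random partitions $\cP_k$ of $N$, $k_0\le k\le k_1$, with the following properties.
\begin{enumerate}[\upshape (i)]
\item $\cP_{k_1}=\{N\}$, each $\cP_k$ is $2^k$-bounded, and $\cP_k$ refines $\cP_{k+1}$.
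\item Let $k_0\le k<k_1$, $r=2^{k-1}$ and $x,y\in N$. The probability $p_k(x,y)$ that $x$ and $y$ are separated by $\cP_k$ but not by $\cP_{k+1}$ satisfies
\begin{equation}\label{e:pk}
p_k(x,y)\le\frac{4}{r^\alpha}\sum_{e\in\widetilde M}|F_x(e)-F_y(e)|\,\theta\Big(\frac{|e|}{r}\Big)+34\Lambda\,\frac{d(x,y)}{r}.
\end{equation}
\end{enumerate}
\end{prop}
\begin{proof}
For $x\in N$ and $r=2^{k-1}$ with $k_0\le k<k_1$, define
$$f_{x,r}(v)=r^{\alpha-1}\max\{r/2-d(x,v),0\},\qquad v\in M.$$
For every edge $e=(v,w)$ we have $|f_{x,r}(v)-f_{x,r}(w)|\le r^{\alpha-1}\min(|e|,r)$. Hence
\begin{equation}\label{e:bump}
|\nabla f_{x,r}(e)|\le\theta(|e|/r),\quad\text{and}\quad \nabla f_{x,r}(e)=0\ \text{ unless $v$ or $w$ lies in $B(x,r/2)$.}
\end{equation}
In particular, these functions are Lipschitz on $M^\alpha$. Apply Lemma \ref{l:local} to $M^\alpha$, the set $N$ and this finite family to obtain the vectors $F_x$. Note that $\Lambda>1$.

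We construct the partitions by downward induction on $k$, starting from $\cP_{k_1}=\{N\}$. Suppose that $\cP_{k+1}$ has been drawn, let $Q$ be one of its classes, and put $r=2^{k-1}$. Then $\diam Q\le4r$. Let $z$ be the first point of $Q$ in a fixed ordering of $N$.

Let $\chi(t)=\min\{1,\max\{0,2-2t\}\}$. This function is $2$-Lipschitz, equals $1$ for $t\le1/2$, and vanishes for $t\ge1$. For $x\in Q$ put
$$a_x(v,w)=|F_x(v,w)-F_z(v,w)|+|F_x(w,v)-F_z(w,v)|.$$
Let $L=\widetilde M\cup\{*\}$, where $*$ is an additional symbol, and define $m_x\in\ell_1(L)$ by
$$m_x(v,w)=a_x(v,w)\,\chi\Big(\frac{d(x,v)}{r}\Big)\,\theta\Big(\frac{d(v,w)}{r}\Big),\qquad m_x(*)=f_{x,r}(z).$$

\begin{claim}\label{c:mass}
For every $x\in Q$ we have $\|m_x\|\ge r^\alpha/2$.
\end{claim}
\begin{proof}
By Lemma \ref{l:local} and \eqref{e:bump},
$$\frac{r^\alpha}{2}-m_x(*)=f_{x,r}(x)-f_{x,r}(z)=\langle\nabla f_{x,r},F_x-F_z\rangle\le\sum_{\substack{(v,w)\in\widetilde M\\ v\in B(x,r/2)}}a_x(v,w)\,\theta\Big(\frac{d(v,w)}{r}\Big).$$
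The cutoff $\chi(d(x,v)/r)$ equals $1$ in every term of the last sum. So this sum is at most $\sum_{e\in\widetilde M}m_x(e)$.
\end{proof}

\begin{claim}\label{c:lip}
For all $x,y\in Q$ we have
$$\|m_x-m_y\|\le2\sum_{e\in\widetilde M}|F_x(e)-F_y(e)|\,\theta(|e|/r)+17\Lambda r^{\alpha-1}d(x,y).$$
\end{claim}
\begin{proof}
Since $\chi,\theta\le1$ and $\chi$ is $2$-Lipschitz, every edge $e$ satisfies
$$|m_x(e)-m_y(e)|\le|a_x(e)-a_y(e)|\,\theta(|e|/r)+a_y(e)\,\frac{2d(x,y)}{r}.$$
The vector $F_z$ drops out of the first term, because
$$|a_x(v,w)-a_y(v,w)|\le|F_x(v,w)-F_y(v,w)|+|F_x(w,v)-F_y(w,v)|.$$
So the first terms add up to at most $2\sum_e|F_x(e)-F_y(e)|\theta(|e|/r)$. Next,
$$\sum_ea_y(e)=2\|F_y-F_z\|\le2\Lambda(4r)^\alpha\le8\Lambda r^\alpha,$$
so the second terms add up to at most $16\Lambda r^{\alpha-1}d(x,y)$. Finally, $|m_x(*)-m_y(*)|\le r^{\alpha-1}d(x,y)$.
\end{proof}

Apply Lemma \ref{l:sample} to $(m_x)_{x\in Q}$ and split $Q$ into the level sets of the resulting random map $g$. If $g(x)=(v,w)$, then $d(x,v)<r$. If $g(x)=*$, then $d(x,z)<r/2$. Thus every level set has diameter at most $2r=2^k$. Doing this in each class of $\cP_{k+1}$ defines $\cP_k$, and (i) holds.

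By Lemma \ref{l:sample} and the two claims, the conditional probability that two points $x,y\in Q$ are separated at this step is at most $2r^{-\alpha}\|m_x-m_y\|$, which is at most the right-hand side of \eqref{e:pk}. That bound depends neither on $Q$ nor on $z$, so (ii) follows.
\end{proof}

\section{Spaces of H\"older functions}

\begin{proof}[Proof of Theorem \ref{t:holder}]
The implications (i)$\Rightarrow$(ii)$\Rightarrow$(iii) are clear.

We prove (iii)$\Rightarrow$(iv) together with the lower estimate for $\lambda(M^\alpha)$. Fix $\Lambda>\lambda(M^\alpha)$ and a finite set $N\subset M$. Apply Proposition \ref{p:main} with $2^{k_0}$ smaller than every nonzero distance in $N$, so that $\cP_{k_0}$ consists of singletons. For $x\ne y$ there is a unique $k$ such that $x$ and $y$ are separated by $\cP_k$ but not by $\cP_{k+1}$. Put $\rho(x,y)=2^{(k+1)\alpha}$. Since the partitions are nested, $\rho$ is an ultrametric. Since $\cP_{k+1}$ is $2^{k+1}$-bounded, $\rho\ge d^\alpha$.

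Write $r_k=2^{k-1}$ and $t=d(x,y)$. We have $p_k(x,y)=0$ unless $4r_k\ge t$. Therefore \eqref{e:pk} gives
\begin{align*}
\E\rho(x,y)&=\sum_k(4r_k)^\alpha p_k(x,y)\\
&\le16\sum_{e}|F_x(e)-F_y(e)|\sum_{k\in\zet}\theta\Big(\frac{|e|}{r_k}\Big)+34\cdot4^\alpha\Lambda t\sum_{k\setsep r_k\ge t/4}r_k^{\alpha-1}.
\end{align*}
By \eqref{e:theta}, the first term is at most $32\Lambda t^\alpha/(\alpha(1-\alpha))$. The last sum is at most $2(t/4)^{\alpha-1}/(1-\alpha)$, so the second term is at most $272\Lambda t^\alpha/(1-\alpha)$. Hence $u(M^\alpha)\le304\Lambda/(\alpha(1-\alpha))$.

Next we prove (iv)$\Rightarrow$(i) together with the upper estimate. This is the known direction, and it does not use the snowflake structure. So we show that every infinite separable space $(M,d)$ with $u(M)<C$ satisfies $\lambda(M)\le8C$ and $\F(M)\simeq\ell_1$.

Enumerate a countable dense set $D$ starting with $0$, and take $\rho$ from Lemma \ref{l:compact}(i). For $x\in D$ and $k\in\zet$, let $x_k$ be the first point of $\{y\in D\setsep\rho(x,y)\le2^k\}$. Then $d(x_k,x_{k+1})\le2^{k+1}$, we have $x_k=0$ for large $k$, and $x_k\to x$ as $k\to-\infty$. Thus the random vector
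$$H_x=\sum_{k\setsep x_k\ne x_{k+1}}d(x_k,x_{k+1})\,\mathbf 1_{(x_k,x_{k+1})}\in\ell_1(\widetilde D)$$
satisfies $\partial H_x=\delta_x$, and $H_0=0$. If $2^k\ge\rho(x,y)$, then $x_k=y_k$ and $x_{k+1}=y_{k+1}$. Consequently,
$$\|H_x-H_y\|\le2\sum_{k\setsep 2^k<\rho(x,y)}2^{k+1}\le8\rho(x,y).$$
Lemma \ref{l:flows} now applies to $F_x=\E H_x$.

Finally, let $M$ be compact. Then $\lip_0(M^\alpha)^*=\F(M^\alpha)$ \cite{We}, so (v) implies (i). Conversely, if (i) holds, then $\lip_0(M^\alpha)$ is an infinite-dimensional $\mathcal L_\infty$-space \cite{LR}. It embeds isomorphically into $c_0$ by a theorem of Kalton \cite{Ka}. Every infinite-dimensional $\mathcal L_\infty$-subspace of $c_0$ is isomorphic to $c_0$ by a theorem of Johnson and Zippin \cite{JZ}.
\end{proof}

If we do not prescribe the exponent, the condition involves only one scale at a time.

\begin{cor}\label{c:some}
Let $M$ be an infinite separable metric space. Then $\F(M^\alpha)\simeq\ell_1$ for some $0<\alpha<1$ if and only if there is $K\ge1$ with the following property. For every finite $N\subset M$ and every $\Delta>0$, some random $\Delta$-bounded partition of $N$ separates each pair at distance at most $\Delta/K$ with probability at most $1/2$.
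\end{cor}
\begin{proof}
Suppose that $\F(M^\alpha)\simeq\ell_1$. By Theorem \ref{t:holder}, there is $C\ge1$ such that every finite $N$ carries a random ultrametric $\rho\ge d^\alpha$ with $\E\rho\le Cd^\alpha$. Its closed balls of radius $\Delta^\alpha$ form a $\Delta$-bounded partition. By Markov's inequality, $K=(2C)^{1/\alpha}$ works.

Conversely, put $\Theta=5K$ and choose $0<\alpha<1$ with $\Theta^\alpha<2$. Fix a finite set $N$. Take independent partitions as in the statement for $\Delta=\Theta^k$, $k\in\zet$, choosing the trivial one when $\Theta^k\ge\diam N$. Let $g_k$ send each point to the first point of its class in the $k$-th partition. Choose $k_0$ with $\Theta^{k_0}$ smaller than every nonzero distance in $N$. Define $x_{k_0}=x$ and $x_k=g_k(x_{k-1})$ for $k>k_0$, so that $d(x,x_k)\le2\Theta^k$.

For $x\ne y$ let $\kappa(x,y)$ be the first $k$ with $x_k=y_k$. Then $\rho=(4\Theta^{\kappa})^\alpha$ is an ultrametric dominating $d^\alpha$. Suppose that $\Theta^{j-1}<d(x,y)\le\Theta^j$. For $k\ge j$ we have $d(x_k,y_k)\le5\Theta^k=\Theta^{k+1}/K$, so independence gives $\PP[\kappa(x,y)>j+n]\le2^{-n}$ for $n\ge0$. Hence
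$$\E\rho(x,y)\le(4\Theta)^\alpha d(x,y)^\alpha\Big(1+\sum_{n\ge0}2^{-n}\Theta^{\alpha(n+1)}\Big).$$
The series converges, so $u(M^\alpha)<\infty$ and Theorem \ref{t:holder} applies.
\end{proof}

The following standard estimate will be used to compute projection constants, and again in the next section.

\begin{lemma}\label{l:snow}
For $0<\alpha<1$ we have $u(M^\alpha)\le4\sigma(M)^\alpha/(\alpha(1-\alpha))$.
\end{lemma}
\begin{proof}
Let $\sigma>\sigma(M)$ and let $N$ be finite. For each $k\in\zet$ take a random $2^k$-bounded partition of $N$ witnessing $\sigma$, choosing the trivial one when $2^k\ge\diam N$. For $x\ne y$ put $\rho(x,y)=2^{(k+1)\alpha}$, where $k$ is the largest index for which $x$ and $y$ are separated. This is an ultrametric dominating $d^\alpha$. With $t=\sigma d(x,y)$,
$$\E\rho(x,y)\le\sum_{k\in\zet}2^{(k+1)\alpha}\min(1,2^{-k}t)=2^\alpha t^\alpha\sum_{k\in\zet}\theta(2^{-k}t),$$
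and we conclude by \eqref{e:theta}.
\end{proof}

\begin{cor}\label{c:cube}
Let $0<\alpha<1$. The projection constant of the space of $\alpha$-H\"older functions on the Euclidean cube $[0,1]^n$ is comparable to $n^{\alpha/2}$, with constants depending only on $\alpha$.
\end{cor}
\begin{proof}
The separation modulus of $\ell_2^n$ is at most a constant multiple of $\sqrt n$ \cite{CCGGP}. So the upper bound follows from Lemma \ref{l:snow} and Theorem \ref{t:holder}.

For the lower bound, consider a partition of $\{0,1\}^n$ whose classes have Hamming diameter at most $n/4$. Fix a point in each class, and orient every edge of the Hamming cube inside that class towards this point. Each vertex is the tail of at most $n/4$ edges. So at most $2^nn/4$ edges lie inside classes, and
\begin{equation}\label{e:half}
\text{at least half of the $n2^{n-1}$ edges of the Hamming cube are separated.}
\end{equation}
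Let $\rho$ be an ultrametric on $\{0,1\}^n$ that dominates the $\alpha$-th power of the Euclidean metric. Then \eqref{e:half} applies to its closed balls of radius $(\sqrt n/2)^\alpha$. Hence the average of $\rho$ over the edges is at least $\frac12(\sqrt n/2)^\alpha$. This bounds $u$ from below, and Theorem \ref{t:holder} completes the proof.
\end{proof}

\section{Arbitrary metric spaces}

\begin{proof}[Proof of Theorem \ref{t:general}]
(i) Let $\Lambda>\lambda(M)$, let $N$ be finite, and let $2^k\le\Delta<2^{k+1}$. Apply Proposition \ref{p:main} with $\alpha=1$ and $k_0\le k<k_1$. Since $\theta\le1$, the estimate \eqref{e:pk} gives $p_j(x,y)\le38\Lambda d(x,y)/2^{j-1}$. Thus the $\Delta$-bounded partition $\cP_k$ separates $x$ and $y$ with probability at most
$$\sum_{j\ge k}p_j(x,y)\le\frac{152\Lambda d(x,y)}{2^k}\le\frac{304\Lambda d(x,y)}{\Delta}.$$

(ii) We follow the extension method of Lee and Naor \cite{LN}. We may assume that $N$ is closed and contains $0$. Put $h=\dist(\cdot,N)$. Choose a countable dense set $D\subset M$ such that $D\cap N$ is dense in $N$, and a map $\pi:D\to N$ with $d(x,\pi(x))\le2h(x)$.

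Fix $\sigma>\max\{1,\sigma(M)\}$. Let $g_k$ be the random map from Lemma \ref{l:compact}(ii) for $\Delta=2^k$. Then $d(x,\pi g_k(x))\le2h(x)+3\cdot2^k$. So $G_k(x)=\E\,\delta_{\pi g_k(x)}$ is a well-defined element of $\F(N)$, and
\begin{align}
\|G_k(x)-\delta_x\|&\le2h(x)+3\cdot2^k,\label{e:G1}\\
\|G_k(x)-G_k(y)\|&\le\frac{\sigma d(x,y)}{2^k}\big(2h(x)+2h(y)+6\cdot2^k+d(x,y)\big).\label{e:G2}
\end{align}
Let $\varphi_k$ be the function on $(0,\infty)$ that equals $1$ at $2^k$, vanishes at the other integer powers of $2$, and is affine between consecutive powers. These functions add up to $1$, and $\varphi_k$ is $2^{1-k}$-Lipschitz. Define $S:D\to\F(N)$ by $S(x)=\delta_x$ for $x\in N$ and
$$S(x)=\sum_{k\in\zet}\varphi_k(h(x))\,G_k(x),\qquad x\notin N.$$
Only indices with $2^k<2h(x)$ contribute, so $\|S(x)-\delta_x\|\le8h(x)$ by \eqref{e:G1}.

Let $x,y\in D$ with $h(x)\ge h(y)$. If $d(x,y)\ge h(x)/2$, then
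$$\|S(x)-S(y)\|\le d(x,y)+16h(x)\le33\,d(x,y).$$
Otherwise $h(x)/2<h(y)\le h(x)$, and we write
$$S(x)-S(y)=\sum_k\varphi_k(h(x))\big(G_k(x)-G_k(y)\big)+\sum_k\big(\varphi_k(h(x))-\varphi_k(h(y))\big)\big(G_k(y)-\delta_y\big).$$
Only the at most three indices with $h(x)/4<2^k<2h(x)$ contribute. By \eqref{e:G1} and \eqref{e:G2}, each term has norm at most an absolute constant times $\sigma d(x,y)$.

Thus $S$ is Lipschitz. It extends to an operator from $\F(M)$ to $\F(N)$ that fixes $\delta_x$ for $x\in D\cap N$, and is therefore a projection onto $\F(N)$. The last assertion of (ii) follows from Pe{\l}czy\'nski's theorem \cite{Pe}.

(iii) Combine (i), Lemma \ref{l:snow} and Theorem \ref{t:holder}.
\end{proof}

\begin{remark}
The proof of (ii) also shows that every Lipschitz map from a subset of $M$ into an arbitrary Banach space extends to $M$, and that the Lipschitz constant grows at most by an absolute multiple of $\lambda(M)$. Indeed, it suffices to compose $S$ with the linearization of the map.
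\end{remark}

\begin{remark}\label{r:line}
Theorem \ref{t:holder} does not extend to $\alpha=1$. The space $\Lip_0([0,1])=L_\infty$ is injective, whereas $u([0,1])=\infty$. To see the latter, let $\rho\ge d$ be an ultrametric on $2^n+1$ equally spaced points of $[0,1]$. For each $1\le j\le n$, at least $2^{j-1}$ consecutive pairs satisfy $\rho\ge2^{-j}$. So the sum of $\rho$ over consecutive pairs is at least $n/4$, while the sum of their distances is $1$.
\end{remark}

\section{Hyperbolic graphs}

\begin{proof}[Proof of Theorem \ref{t:hyp}]
Suppose first that $\Lip_0(G)$ is injective. By Theorem \ref{t:general}, there is a finite $\sigma>\sigma(G)$. For $R\in\mathbb N$, let $g$ be the random map from Lemma \ref{l:compact}(ii) with $D=G$ and $\Delta=R$, and let $\mu_x$ be the law of $g(x)$. Then $\mu_x$ is supported in $B(x,R)$, and $\|\mu_x-\mu_y\|\le2\sigma/R$ for adjacent $x,y$. So $G$ has property A. This also proves (ii)$\Rightarrow$(iii), and (i)$\Rightarrow$(ii) is clear.

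For (iv)$\Rightarrow$(i), let $H_x=\sum d(v,w)\mathbf 1_{(v,w)}$, where the sum runs over the oriented edges of the path from $x$ to $0$ in $T$. Then $\partial H_x=\delta_x$ and $\|H_x-H_y\|=d_T(x,y)$. So Lemma \ref{l:flows} applies to $F_x=\E H_x$.

It remains to prove (iii)$\Rightarrow$(iv). Write $|x|=d(x,0)$ and $(x|y)=\frac12(|x|+|y|-d(x,y))$. For each vertex $x$ fix a geodesic $\gamma_x$ from $0$ to $x$. Since triangles in $G$ are uniformly thin, there is an integer $\delta\ge1$ such that
\begin{equation}\label{e:thin}
d(\gamma_x(t),\gamma_y(t))\le\delta\qquad\text{for all integers }0\le t\le(x|y).
\end{equation}
Apply property A with $\varepsilon=1/(2\delta)$, and then Lemma \ref{l:sample}. We obtain $R\in\mathbb N$ and a random map $g:G\to G$ with
$$d(x,g(x))\le R,\qquad\PP[g(x)\ne g(y)]\le\frac{d(x,y)}{2\delta}.$$
Let $g_1,g_2,\dots$ be independent copies of $g$, and put $S=6R+2\delta$.

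We assign a parent $p(x)$ to every vertex $x\ne0$. If $jS<|x|<(j+1)S$, let $p(x)=\gamma_x(jS)$. If $|x|=jS$ with $j\ge1$, let
$$x'=\gamma_x(jS-S/2),\qquad x''=g_j(x'),\qquad p(x)=\gamma_{x''}((j-1)S).$$
This makes sense because $|x''|\ge jS-S/2-R\ge(j-1)S$. In both cases $|p(x)|<|x|$ and $d(x,p(x))\le S+2R\le2S$. So the edges $\{x,p(x)\}$ form a random tree $T$ rooted at $0$.

\begin{claim}\label{c:merge}
If $|x|=|y|=jS$ and $d(x,y)\le\delta$, then $\E\,d_T(x,y)\le8S$.
\end{claim}
\begin{proof}
We use induction on $j$, the case $j=0$ being trivial. Let $j\ge1$. Since $(x|y)\ge jS-\delta/2\ge jS-S/2$, we have $d(x',y')\le\delta$ by \eqref{e:thin}. Hence $x''=y''$, and so $p(x)=p(y)$, with probability at least $1/2$. Moreover, in every outcome,
$$(x''|y'')\ge|x''|-d(x'',y'')\ge jS-S/2-R-(2R+\delta)=(j-1)S.$$
Thus $d(p(x),p(y))\le\delta$ by \eqref{e:thin}. The vertices $p(x)$ and $p(y)$ depend only on $g_j$, while tree distances between vertices $v$ with $|v|=(j-1)S$ depend only on $g_1,\dots,g_{j-1}$. Therefore $\E\,d_T(x,y)\le4S+\frac12\cdot8S=8S$.
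\end{proof}

Now let $x,y$ be adjacent with $|x|\le|y|$, and let $jS\le|x|<(j+1)S$. Put $\hat x=x$ if $|x|=jS$ and $\hat x=p(x)$ otherwise, and define $\hat y$ in the same way. Then $|\hat x|=|\hat y|=jS$, and we check that $d(\hat x,\hat y)\le\delta$.

If $|y|=jS$, then $\hat x$ and $\hat y$ are adjacent. If $jS<|y|<(j+1)S$, then $(x|y)\ge jS$ and \eqref{e:thin} applies to $x$ and $y$. If $|y|=(j+1)S$, then $d(x,y'')\le1+S/2+R$ and $|y''|\ge(j+1)S-S/2-R$. So $(x|y'')\ge(j+1)S-S/2-R-1\ge jS$, and \eqref{e:thin} applies to $x$ and $y''$.

The vertices $\hat x,\hat y$ depend only on $g_{j+1}$, so Claim \ref{c:merge} gives $\E\,d_T(x,y)\le4S+8S$. By the triangle inequality, $\E\,d_T\le12S\,d$ on all of $G$.
\end{proof}

\begin{remark}
Both possibilities occur among hyperbolic graphs. Graphs of finite asymptotic dimension have property A (see \cite{HR}), so Theorem \ref{t:hyp} applies positively to curve graphs of surfaces \cite{BF}.

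On the other hand, let $H$ be a countable connected graph containing the Hamming cubes of all dimensions isometrically, and let $G$ be the combinatorial horoball over $H$ \cite{GM}. The graph $G$ is hyperbolic, contains $H$ as a subgraph, and its sets of bounded diameter meet $H$ in sets of uniformly bounded $H$-diameter. If $G$ had property A, Lemma \ref{l:sample} would give a random bounded partition separating each edge with probability at most $1/4$. This contradicts \eqref{e:half} for large $n$. Hence $\F(G)\not\simeq\ell_1$.
\end{remark}

\section{Open problems}

By Remark \ref{r:line}, a characterization valid for all metric spaces must allow trees that are not ultrametric. Theorems \ref{t:holder} and \ref{t:hyp} answer the following question affirmatively for snowflakes and for hyperbolic graphs. In general, our argument loses a constant at each scale, because \eqref{e:theta} fails for $\alpha=1$.

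\begin{question}
Suppose that $\Lip_0(M)$ is injective. Is there $C$ such that every finite subset of $M$ carries a random tree metric $\rho\ge d$ with $\E\rho\le Cd$?
\end{question}

The proof of Claim \ref{c:mass} uses the projection to attach a location in $M$ to each coordinate of $\ell_1$. An isomorphic embedding into $L_1$, as considered in \cite{CDW}, does not obviously provide such locations.

\begin{question}
If $\F(M)$ embeds into $L_1$, must $\Lip_0(M)$ be injective? Is this true at least for snowflakes?
\end{question}

By Theorem \ref{t:general}(iii) applied to $M^\alpha$, the relation $\F(M^\alpha)\simeq\ell_1$ implies $\F(M^\beta)\simeq\ell_1$ for all $0<\beta<\alpha$. We do not know whether the exponent can also be increased.

\begin{question}
If $\F(M^\alpha)\simeq\ell_1$ for one $0<\alpha<1$, does the same hold for every $0<\alpha<1$?
\end{question}

\end{document}
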